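\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm, amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{col}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\title{Transcendental Values of the Shannon Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We show that the Shannon capacity of a finite graph can be a transcendental number, and that there are arbitrarily many graphs with algebraically independent capacities. We construct a family of graphs for which the independence number of every strong product is known exactly. For disjoint unions and joins of these graphs, the capacity is the minimum of a convex function on an interval. Transcendental values are obtained by placing the minimal point at $\log 2/\log 3$ and then tilting the function.
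\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}
Two vertices of a finite simple graph $G$ are called \emph{distinguishable} if they are distinct and not adjacent. The independence number $\alpha(G)$ is the largest size of a set of pairwise distinguishable vertices. The strong product $G_1\boxtimes\cdots\boxtimes G_n$ has vertex set $V(G_1)\times\cdots\times V(G_n)$, and two of its vertices are distinguishable exactly when they are distinguishable in some coordinate. Writing $G^n$ for the $n$-th strong power, Shannon (\cite{Sh}) defined the capacity of $G$ by
$$\Theta(G)=\lim_{n\to\infty}\alpha(G^n)^{1/n}.$$
Its logarithm is the best rate of error-free communication over a channel whose confusable pairs of letters are the edges of $G$.

Exact values of $\Theta$ are hard to obtain. Lov\'asz (\cite{Lo}) proved $\Theta(C_5)=\sqrt5$ by means of an upper bound $\vartheta(G)$, and Haemers (\cite{Ha1}, \cite{Ha2}) found a rank bound which is sometimes smaller. The capacity of $C_7$ is still unknown (see \cite{BPZ} for recent lower bounds). The limit need not be attained at a finite power (\cite{GW}), and the sequence $\alpha(G^n)^{1/n}$ can behave very irregularly (\cite{AL}).

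The Lov\'asz bound is the value of a semidefinite program with rational coefficients, so it is an algebraic number, and the Haemers bound is an integer. Block codes and codes described by finite automata (see \cite{Me}) have algebraic growth rates. To our knowledge, every capacity determined in the literature is algebraic. This leaves a basic question about the values of $\Theta$.

\smallskip
\noindent{\bf Question.} Is the Shannon capacity of a finite graph always an algebraic number?
\smallskip

We answer it in the negative. The plan of the proof comes from Sun's work \cite{Su} on pseudo-Anosov maps. Sun studied the point where the dilatation function attains its minimum on a fibered face. He showed that its coordinates are quotients of logarithms of algebraic numbers, and he used prime factorization to certify in examples that they are irrational. He also tilted the face by an integer parameter, and proved that only finitely many tilts give a rational point.

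We will express a Shannon capacity as the minimum of a convex function on a segment, make the minimal point an irrational quotient of logarithms, and tilt by an integer parameter. There is one difference. In \cite{Su} the minimal value is algebraic, and tilting moves the minimal point. Here tilting keeps the point and changes the value, and the exceptional tilts are controlled by the Six Exponentials Theorem.

It is known that capacities can be written as minima. Zuiddam (\cite{Zu}) proved that $\Theta(G)$ is the minimum over the asymptotic spectrum of graphs. Vrana (\cite{Vr}) showed how to interpolate between points of this spectrum, and Zeiss (\cite{Ze}) recently used such interpolation in counterexamples to a Hedetniemi-type conjecture for capacity. Interpolation gives upper bounds, and our main task is to find graphs with codes that meet them. Exact formulas of a similar shape are known for other problems, namely for tight tensors (\cite{St}) and for the simultaneous capacity of a family of graphs (\cite{GKV}).

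\subsection{Main Results}
We write $G+H$ for the disjoint union of two graphs. The join $G\vee H$ is obtained from $G+H$ by adding all edges between $G$ and $H$.

\begin{thm}\label{main}
There is a finite graph whose Shannon capacity is transcendental. Moreover, for every $m$ there are $m$ finite graphs whose Shannon capacities are algebraically independent over $\mathbb{Q}$.
\end{thm}

The combinatorial part of the proof is the following identity.

\begin{thm}[Product Theorem]\label{product}
Let $D\geq 2$ be an integer and put $c_D=2^{48D^3}$. There are graphs $G_D(a,b)$, indexed by $a,b\in\{1,\dots,D\}$, such that for every $n\geq1$ and all pairs $(a_1,b_1),\dots,(a_n,b_n)$,
$$\alpha\big(G_D(a_1,b_1)\boxtimes\cdots\boxtimes G_D(a_n,b_n)\big)=c_D^{\,n}\cdot\min\{a_1\cdots a_n,\ b_1\cdots b_n\}.$$
\end{thm}

In Section \ref{formulasec}, we deduce two formulas for the capacity.

\begin{thm}\label{formula}
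Let $G_i=G_D(a_i,b_i)$ for $i=1,\dots,k$. Then
\begin{align}
\Theta(G_1+\cdots+G_k)&=c_D\cdot\min_{0\leq t\leq1}\ \sum_{i=1}^k a_i^tb_i^{1-t},\label{sumformula}\\
\Theta(G_1\vee\cdots\vee G_k)&=c_D\cdot\min_{0\leq t\leq1}\ \max_{1\leq i\leq k} a_i^tb_i^{1-t}.\label{joinformula}
\end{align}
\end{thm}

In Section \ref{tiltsec}, we choose the pairs so that the minimal point in (\ref{joinformula}) is $\log2/\log3$.

\begin{thm}[Tilting Theorem]\label{tilt}
For every integer $\ell\geq2$ there are an explicit graph $H_\ell$ and a positive integer $N_\ell$ with
$$\Theta(H_\ell)=N_\ell\cdot\ell^{\,\log2/\log3}.$$
This number is transcendental for all primes $\ell\neq3$, with at most one exception.
\end{thm}

In particular, at least one of the two graphs $H_2$ and $H_5$ has transcendental capacity. Our proof does not tell which one. The Four Exponentials Conjecture would imply that both do, but no result of this paper depends on a conjecture. In Section \ref{example} we write down these two graphs and give some consequences of transcendence.

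The Product Theorem is proved by two constructions.

{\bf First Construction.} In Section \ref{cons1} we take a graph $X$ and its complement $Y$, such that the Haemers bound is sharp for $X$ and the Lov\'asz bound is sharp for $Y$. We find two disjoint sets of vertices, each of which already realizes both bounds. The choice between the two sets is a bit of information which adds nothing to the bound for $X$ or to the bound for $Y$. Nevertheless the bit can be read without error when it is written in both factors of $X\boxtimes Y$.

{\bf Second Construction.} In Section \ref{cons2} we use such bits to write one integer twice, in the radices $a_1,\dots,a_n$ in copies of $X$, and in the radices $b_1,\dots,b_n$ in copies of $Y$. Two different integers have different digits at comparable scales in the two expansions. So each digit has to be paired with only a bounded number of others, and the same finite graphs work for all $n$.

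\section{Lov\'asz's and Haemers' Work on Upper Bounds}\label{bounds}

We recall the two bounds in the form that we need. Nothing in this section is new; see \cite{Lo}, \cite{Ha2} and \cite{Kn}.

The \emph{Lov\'asz number} $\vartheta(G)$ is the least $\lambda$ for which there are unit vectors $\psi$ and $\varphi_v$, $v\in V(G)$, in a Euclidean space such that $\langle\varphi_v,\psi\rangle^2\geq1/\lambda$ for all $v$, and $\langle\varphi_u,\varphi_v\rangle=0$ for all distinguishable $u,v$.

The \emph{Haemers rank} $R(G)$ over $\mathbb{F}_2$ is the least $d$ for which there are vectors $p_v,q_v\in\mathbb{F}_2^d$, $v\in V(G)$, such that $p_v\cdot q_v=1$ for all $v$, and $p_u\cdot q_v=0$ for all distinguishable $u,v$.

We write $G[U]$ for the subgraph induced on a set $U$ of vertices.

\begin{prop}\label{rules}
Let $F$ be either $\vartheta$ or $R$.
\begin{enumerate}
\item[(a)] $\alpha(G)\leq F(G)$, and $F(G)=1$ if $G$ is complete.
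\item[(b)] $F(G[U])\leq F(G)$.
\item[(c)] $F(G\boxtimes H)\leq F(G)F(H)$.
\item[(d)] If $U_1,\dots,U_k$ partition $V(G)$, then $F(G)\leq\sum_jF(G[U_j])$.
\item[(e)] $F(G\vee H)\leq\max\{F(G),F(H)\}$.
\end{enumerate}
\end{prop}

\begin{proof}
On an independent set, the $p_v$ are linearly independent and the $\varphi_v$ are orthonormal. This gives the inequality in (a), by counting dimensions and by Bessel's inequality. For a complete graph we take all vectors equal. For (b) we restrict the vectors, and for (c) we take tensor products.

For (d) we take the direct sum of the spaces used for the parts. In the case of $\vartheta$, if the parts have values $\lambda_j$ and vectors $\psi_j$, we put $\lambda=\sum\lambda_j$ and $\psi=\sum\sqrt{\lambda_j/\lambda}\,\psi_j$. For (e) we place both systems of vectors in one space, with the same $\psi$ in the case of $\vartheta$. No further condition arises, since no vertex of $G$ is distinguishable from a vertex of $H$ in the join.
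\end{proof}

\section{A Pair of Complementary Graphs}\label{cons1}

Write $|u|$ for the Hamming weight of $u\in\mathbb{F}_2^{16}$, and let $\Omega$ be the set of words of odd weight. For $u,v\in\Omega$ the weight $|u+v|$ is even.

\begin{defn}
The graphs $X$ and $Y$ have vertex set $\Omega$. Distinct words $u,v$ are distinguishable in $X$ if $|u+v|\equiv2\pmod4$, and they are distinguishable in $Y$ if $|u+v|\equiv0\pmod4$. In the remaining cases they are adjacent.
\end{defn}

Thus any two distinct words are distinguishable in exactly one of $X$ and $Y$. Translation by a word of even weight is an automorphism of both graphs.

These graphs come from a quadratic form over $\mathbb{F}_2$. Graphs of this kind are known to separate $R$ from $\vartheta$ (\cite{Pe}, \cite{LMMOR}). The idea of bounding a graph and its complement by two different methods, and then using the diagonal of their product as a code, is due to Haemers (\cite{Ha1}) and Alon (\cite{Al}).

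\begin{lem}\label{global}
$R(X)\leq16$ and $\vartheta(Y)\leq256$.
\end{lem}

\begin{proof}
For $u\in\Omega$, let $\epsilon(u)=(|u|-1)/2\bmod2$. Since $|u+v|$ equals $|u|+|v|$ minus twice the number of common nonzero coordinates,
\begin{equation}\label{parity}
\tfrac12|u+v|\equiv1+\epsilon(u)+\epsilon(v)+u\cdot v\pmod2.
\end{equation}

Let $\mathbf{1}$ be the all-one word, and put $p_u=q_u=u+\epsilon(u)\mathbf{1}\in\mathbb{F}_2^{16}$. We have $u\cdot\mathbf{1}=1$ and $\mathbf{1}\cdot\mathbf{1}=0$, so
$$p_u\cdot q_v=u\cdot v+\epsilon(u)+\epsilon(v)\equiv1+\tfrac12|u+v|\pmod 2.$$
This is $1$ for $u=v$, and it is $0$ when $u,v$ are distinguishable in $X$. Hence $R(X)\leq16$.

Now consider the real symmetric matrix $E_{uv}=(-1)^{|u+v|/2}$, indexed by $\Omega$. The matrix $((-1)^{u\cdot v})$, indexed by all of $\mathbb{F}_2^{16}$, is symmetric and its square is $2^{16}$ times the identity. So its operator norm is $256$. By (\ref{parity}), $E$ is obtained from a submatrix of it by changing the signs of rows and columns, hence $\|E\|\leq256$. Therefore $(\delta_{uv}-E_{uv}/256)$ is positive semidefinite, and it is the Gram matrix of some vectors $\xi_u$.

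Take a unit vector $\psi$ orthogonal to all $\xi_u$, and put $\varphi_u=\xi_u+\psi/16$. Then
$$\langle\varphi_u,\varphi_v\rangle=\delta_{uv}+\frac{1-E_{uv}}{256},\qquad\langle\varphi_u,\psi\rangle^2=\frac1{256}.$$
We have $E_{uv}=1$ when $u=v$, and also when $u,v$ are distinguishable in $Y$. So the $\varphi_u$ are unit vectors with the required orthogonality, and $\vartheta(Y)\leq256$.
\end{proof}

The extended Hamming code is a subspace of $\mathbb{F}_2^8$ with $16$ words, of weights $0$, $4$ and $8$. Let $K\subset\mathbb{F}_2^{16}$ be the direct sum of two copies of it, on the first and the last eight coordinates. Then $|K|=256$, and all weights in $K$ are divisible by $4$. Let $I=\{e_1,\dots,e_{16}\}$ be the standard basis, and put
$$w=e_1+e_2+e_9+e_{10},\qquad S_0=I+K,\qquad S_1=S_0+w.$$
Both $S_0$ and $S_1$ are subsets of $\Omega$.

\begin{lem}\label{local}
\begin{enumerate}
\item[(a)] $|S_0|=16\cdot256$ and $S_0\cap S_1=\emptyset$.
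\item[(b)] The subset $I$ of $S_0$ is independent in $X$, and the subset $e_1+K$ of $S_0$ is independent in $Y$.
\item[(c)] For $F\in\{\vartheta,R\}$ and $j\in\{0,1\}$, we have $F(X[S_j])\leq16$ and $F(Y[S_j])\leq256$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Since $K$ has no word of weight $2$, the sums $e_i+\kappa$ with $\kappa\in K$ are all different. If $S_0$ met $S_1$, then $w$ would be at Hamming distance at most $2$ from $K$. But each half of $w$ has weight $2$, so it is at distance at least $2$ from any word of weight $0$, $4$ or $8$. Thus the distance from $w$ to $K$ is at least $4$.

(b) Distances between distinct words of $I$ equal $2$, and distances in $e_1+K$ are divisible by $4$.

(c) The set $S_j$ is partitioned into $16$ translates of $K$, which are cliques of $X$. It is also partitioned into $256$ translates of $I$, which are cliques of $Y$. Now apply Proposition \ref{rules} (a) and (d).
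\end{proof}

\section{Product Theorem}\label{cons2}

We fix an integer $D\geq2$ throughout this section.

\subsection{The Graphs $G_D(a,b)$}
Let $\Pi=\{0,\dots,D-1\}\times\{1,\dots,4D^2\}$ and $P=|\Pi|=4D^3$, so that $c_D=(16\cdot256)^P$. We call an element $(r,m)\in\Pi$ a \emph{port} of \emph{color} $r$. For a digit $x\in\{0,\dots,D-1\}$, let
$$U_x=\prod_{(r,m)\in\Pi}S_{\delta_{rx}}\subset\Omega^\Pi.$$
So an element of $U_x$ has a word of $S_1$ at each port of color $x$, and a word of $S_0$ at every other port. The sets $U_x$ are pairwise disjoint by Lemma \ref{local} (a). Let $X^\Pi$ and $Y^\Pi$ be the $P$-th strong powers of $X$ and $Y$, with coordinates indexed by $\Pi$.

\begin{defn}
For $a,b\in\{1,\dots,D\}$, put
$$X_a=X^\Pi[U_0\cup\dots\cup U_{a-1}],\qquad Y_b=Y^\Pi[U_0\cup\dots\cup U_{b-1}],$$
and $G_D(a,b)=X_a\boxtimes Y_b$.
\end{defn}

\begin{lem}\label{upper}
$\vartheta(G_D(a,b))\leq c_D\,a$ and $R(G_D(a,b))\leq c_D\,b$.
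\end{lem}

\begin{proof}
Lemma \ref{global} and Proposition \ref{rules} (b), (c) give
$$R(X_a)\leq16^P,\qquad\vartheta(Y_b)\leq256^P.$$
The graph $X^\Pi[U_x]$ is a strong product of $P$ graphs of the form $X[S_j]$, and similarly for $Y$. So Lemma \ref{local} (c) and Proposition \ref{rules} (c), (d) give
$$\vartheta(X_a)\leq a\cdot16^P,\qquad R(Y_b)\leq b\cdot256^P.$$
It remains to multiply the two bounds for $\vartheta$, and the two bounds for $R$.
\end{proof}

\subsection{Comparing Two Expansions of an Integer}
Take $a_1,\dots,a_n$ and $b_1,\dots,b_n$ in $\{1,\dots,D\}$. Put $A_i=a_1\cdots a_i$ and $B_j=b_1\cdots b_j$, with $A_0=B_0=1$, and let $M=\min\{A_n,B_n\}$. An integer $0\leq z<M$ has two mixed radix expansions, with digits
$$x_i(z)=\lfloor z/A_{i-1}\rfloor\bmod a_i,\qquad y_j(z)=\lfloor z/B_{j-1}\rfloor\bmod b_j.$$
We call a pair $(i,j)\in\{1,\dots,n\}^2$ \emph{close} if
$$a_i\geq2,\qquad b_j\geq2,\qquad D^{-2}\leq A_{i-1}/B_{j-1}\leq D^2.$$

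\begin{lem}\label{digits}
\begin{enumerate}
\item[(a)] For each $i$ there are at most $4D$ close pairs $(i,j)$, and the same is true for each $j$.
\item[(b)] For distinct integers $0\leq z,z'<M$, there is a close pair $(i,j)$ with $x_i(z)\neq x_i(z')$ and $y_j(z)\neq y_j(z')$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $j<j'$ and $b_j\geq2$, then $B_{j'-1}\geq2B_{j-1}$. For fixed $i$, the numbers $B_{j-1}$ with $(i,j)$ close lie in an interval whose endpoints have ratio $D^4$. So there are at most $1+4\log_2D\leq4D$ such indices $j$. The argument for fixed $j$ is symmetric.

(b) Put $d=|z-z'|$, and let $h\in\{0,\dots,n\}$ be the largest index with $A_h\leq d$. Since $d<A_n$, we have $h<n$ and $d<A_{h+1}\leq DA_h$. Put $q=\lfloor z/A_h\rfloor$ and $q'=\lfloor z'/A_h\rfloor$. From $A_h\leq d<DA_h$ we get
$$1\leq|q-q'|\leq D.$$
The digits $x_{h+1}(z),\dots,x_n(z)$ form the full expansion of $q$ in the radices $a_{h+1},\dots,a_n$, and likewise for $z'$ and $q'$. So there is a least $i>h$ with $x_i(z)\neq x_i(z')$, and necessarily $a_i\geq2$. The lower digits of $q$ and $q'$ agree, hence $A_{i-1}/A_h$ divides $q-q'$. It follows that
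$$d/D<A_h\leq A_{i-1}\leq DA_h\leq Dd.$$

In the same way we find $j$ with $y_j(z)\neq y_j(z')$, $b_j\geq2$ and $d/D<B_{j-1}\leq Dd$. The pair $(i,j)$ is close.
\end{proof}

\subsection{Construction of the Code}

\begin{proof}[Proof of Theorem \ref{product}]
Let $G=G_D(a_1,b_1)\boxtimes\cdots\boxtimes G_D(a_n,b_n)$, and keep the notation of the previous subsection. By Lemma \ref{upper} and Proposition \ref{rules} (a), (c), we have $\alpha(G)\leq c_D^{\,n}A_n$ and $\alpha(G)\leq c_D^{\,n}B_n$. We have to find an independent set of size $c_D^{\,n}M$.

The $i$-th factor of $G$ has $P$ ports in $X_{a_i}$, which we call $X$-ports, and $P$ ports in $Y_{b_i}$, which we call $Y$-ports. A vertex of $G$ assigns a word of $\Omega$ to each of these $2nP$ ports. Two vertices are distinguishable exactly when their words are distinguishable in $X$ at some $X$-port, or in $Y$ at some $Y$-port.

For each close pair $(i,j)$ and each pair of colors $r,s\in\{0,\dots,D-1\}$, choose an $X$-port of color $r$ in the $i$-th factor and a $Y$-port of color $s$ in the $j$-th factor. These two ports form the \emph{link} $(i,j,r,s)$. By Lemma \ref{digits} (a), at most $4D\cdot D$ links need an $X$-port of a given color in a given factor, and the same holds for $Y$-ports. There are $4D^2$ ports of each color, so we can choose the links to be pairwise disjoint. The other ports are called \emph{free}.

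Let $C$ be the set of all assignments of the following form:
\begin{enumerate}
\item[1)] the two ports of each link carry the same word, which lies in $S_0$;
\item[2)] each free $X$-port carries a word of $I$;
\item[3)] each free $Y$-port carries a word of $e_1+K$.
\end{enumerate}
There are $16\cdot256$ choices for a link, $16$ for a free $X$-port and $256$ for a free $Y$-port. A link contains one port of each kind, so $|C|=16^{nP}256^{nP}=c_D^{\,n}$. All words that occur in $C$ lie in $S_0$.

For $0\leq z<M$, let $C_z$ be the translate of $C$ defined as follows. For every $i$, add $w$ at all $X$-ports of color $x_i(z)$ and at all $Y$-ports of color $y_i(z)$ in the $i$-th factor. The $i$-th component of an element of $C_z$ lies in $U_{x_i(z)}\times U_{y_i(z)}$, so $C_z\subset V(G)$.

Take two distinct elements of one set $C_z$. Translation by $w$ does not affect distinguishability, so we may compare the corresponding elements of $C$. If they differ at a free port, they are distinguishable by Lemma \ref{local} (b). Otherwise they carry $(u,u)$ and $(u',u')$ on some link, with $u\neq u'$. The words $u,u'$ are distinguishable in $X$ or in $Y$, so one of the two ports of this link distinguishes the two elements.

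Now take an element of $C_z$ and an element of $C_{z'}$, with $z\neq z'$. Let $(i,j)$ be the close pair given by Lemma \ref{digits} (b), and consider the link $(i,j,x_i(z),y_j(z))$. In $C_z$ the word $w$ was added at both ports of this link, and in $C_{z'}$ it was added at neither. So the two elements carry $(u,u)$ and $(u',u')$ there, with $u\in S_1$ and $u'\in S_0$. By Lemma \ref{local} (a) we have $u\neq u'$, and again one of the two ports distinguishes them.

Therefore the $M$ sets $C_z$ are pairwise disjoint, and their union is an independent set of size $c_D^{\,n}M$.
\end{proof}

\section{The Minimal Point and Tilting Theorem}

\subsection{Capacity as a Minimum}\label{formulasec}

\begin{proof}[Proof of Theorem \ref{formula}]
Write $c=c_D$. For a vector $\mathbf{n}=(n_1,\dots,n_k)$ of nonnegative integers with sum $n$, put
$$M(\mathbf{n})=\min\Big\{\prod_ia_i^{n_i},\ \prod_ib_i^{n_i}\Big\}.$$
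For a probability vector $p=(p_1,\dots,p_k)$ and $t\in[0,1]$, put
$$L(p,t)=\sum_ip_i\log(a_i^tb_i^{1-t}),\qquad \eta(p)=-\sum_ip_i\log p_i.$$
Since $L$ is affine in $t$, we have $\frac1n\log M(\mathbf{n})=\min_tL(\mathbf{n}/n,t)$.

First let $G=G_1+\cdots+G_k$. Then $G^n$ is the disjoint union of all the products $G_{i_1}\boxtimes\cdots\boxtimes G_{i_n}$, so the Product Theorem gives
\begin{equation}\label{powers}
\alpha(G^n)=c^n\sum_{\mathbf{n}}\binom{n}{n_1,\dots,n_k}M(\mathbf{n}).
\end{equation}
The sum has at most $(n+1)^k$ terms, and the multinomial coefficient lies between $(n+1)^{-k}e^{n\eta(\mathbf{n}/n)}$ and $e^{n\eta(\mathbf{n}/n)}$. Hence
$$\log\frac{\Theta(G)}c=\max_p\min_t\big(\eta(p)+L(p,t)\big).$$
The function $\eta+L$ is continuous, concave in $p$ and affine in $t$, and both variables range over compact convex sets. So the minimax theorem allows us to exchange the maximum and the minimum. Since $\max_p(\eta(p)+L(p,t))=\log\sum_ia_i^tb_i^{1-t}$, we obtain (\ref{sumformula}).

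Now let $G=G_1\vee\cdots\vee G_k$. We say that a vertex of $G^n$ has \emph{type} $\mathbf{n}$ if exactly $n_i$ of its coordinates lie in $G_i$, for each $i$.

\smallskip
{\it Claim.} The largest independent set of vertices of type $\mathbf{n}$ has size $c^nM(\mathbf{n})$.
\smallskip

The vertices of type $\mathbf{n}$ contain an induced copy of the product of $n_i$ copies of $G_i$, $i=1,\dots,k$. So this size is attained, by the Product Theorem.

Conversely, let $C$ be an independent set of vertices of type $\mathbf{n}$. Take either $F=\vartheta$ and $f_i=ca_i$, or $F=R$ and $f_i=cb_i$. In both cases $F(G_i)\leq f_i$ by Lemma \ref{upper}. Put $f=f_1\cdots f_k$, let $G_i'$ be the disjoint union of $f/f_i$ copies of $G_i$, and let $G'=G_1'\vee\cdots\vee G_k'$. By Proposition \ref{rules} (d), (e), we have $F(G')\leq f$.

Under the natural projection $V(G')\to V(G)$, distinct preimages of one vertex are distinguishable, and so are preimages of distinguishable vertices. Thus the full preimage of $C$ is independent in $(G')^n$, and
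$$|C|\prod_i(f/f_i)^{n_i}\leq F(G')^n\leq f^n.$$
So $|C|\leq\prod_if_i^{n_i}$ for both choices of $F$, which proves the claim.

By the claim, $\alpha(G^n)$ lies between $c^n\max_{\mathbf{n}}M(\mathbf{n})$ and $(n+1)^k$ times this number. Using the minimax theorem again, we get
$$\log\frac{\Theta(G)}c=\max_p\min_tL(p,t)=\min_t\max_i\log(a_i^tb_i^{1-t}),$$
and this is (\ref{joinformula}).
\end{proof}

The passage from $G$ to $G'$ in this proof is a simple case of the fractional Haemers bound, for which see \cite{BC}.

\begin{rem}
If the minimum in Theorem \ref{formula} is attained at a rational point, then the capacity is algebraic. For a join, the logarithm of the function to be minimized is convex and piecewise linear. So the minimum is attained at $0$, at $1$, or at a corner
$$t=\frac{\log(b_j/b_i)}{\log\big(a_ib_j/(a_jb_i)\big)}.$$
Like the coordinates of the minimal point in \cite{Su}, this number is rational or transcendental by the Gelfond--Schneider Theorem.
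\end{rem}

\subsection{Tilting Theorem}\label{tiltsec}
Let $u>v\geq2$ be integers. The function $u\cdot\max\{1,vu^{-t}\}$ has a corner at $t=\log v/\log u$. We tilt it by multiplying by $\ell^t$, which adds a linear function to its logarithm. For $1<\ell<u$, the corner is then the unique minimal point.

\begin{prop}\label{value}
Let $u,v,\ell$ be integers with $2\leq v<u$ and $2\leq\ell<u$. Put $D=u^2$ and
$$H(u,v,\ell)=G_D(u\ell,u)\vee G_D(v\ell,uv).$$
Then $\Theta(H(u,v,\ell))=c_D\,u\cdot\ell^{\,\log v/\log u}$.
\end{prop}

\begin{proof}
The two functions in (\ref{joinformula}) are $u\ell^t$ and $uv(\ell/u)^t$. The first is increasing and the second is decreasing. They agree at $t=\log v/\log u$, which lies in $(0,1)$. So their maximum is smallest at this point.
\end{proof}

We use the following theorem of Lang and Ramachandra.

\begin{thm}[Six Exponentials Theorem, \cite{La}, \cite{Ra}]\label{six}
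Let $x_1,x_2$ be complex numbers which are linearly independent over $\mathbb{Q}$, and let $y_1,y_2,y_3$ be complex numbers which are linearly independent over $\mathbb{Q}$. Then at least one of the six numbers $e^{x_iy_j}$ is transcendental.
\end{thm}

\begin{proof}[Proof of Theorem \ref{tilt}]
Put $\tau=\log2/\log3$. Given $\ell\geq2$, let $k$ be the least integer with $3^k>\ell$, and define $H_\ell=H(3^k,2^k,\ell)$. Proposition \ref{value} gives $\Theta(H_\ell)=N_\ell\,\ell^\tau$, with $N_\ell=3^kc_{9^k}$.

Let $\ell$ and $\ell'$ be distinct primes, both different from $3$. By unique factorization, $\tau$ is irrational and $\log3,\log\ell,\log\ell'$ are linearly independent over $\mathbb{Q}$. We apply Theorem \ref{six} to $(x_1,x_2)=(1,\tau)$ and to these three logarithms. The six exponentials are
$$3,\quad\ell,\quad\ell',\quad3^\tau=2,\quad\ell^\tau,\quad(\ell')^\tau.$$
The first four are integers, so $\ell^\tau$ and $(\ell')^\tau$ cannot both be algebraic. Hence at most one prime $\ell\neq3$ gives an algebraic capacity.
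\end{proof}

\subsection{Algebraically Independent Capacities}
To get many independent values, we vary the minimal point as well as the tilt. Call a tuple $(x_1,\dots,x_d)$ of real numbers \emph{admissible} if for every $\varepsilon>0$ there is $T_0$ such that
$$|h_1x_1+\cdots+h_dx_d|\geq\exp(-T^\varepsilon)$$
whenever $T\geq T_0$ and the $h_i$ are integers with $0<\max|h_i|\leq T$. An admissible tuple is linearly independent over $\mathbb{Q}$. We need the following special case of results of Philippon and Diaz.

\begin{thm}[\cite{Ph}, \cite{Di}; see also Chapter 14 of \cite{NP}]\label{large}
Let $d\geq3$, and let $(x_1,\dots,x_d)$ and $(y_1,\dots,y_d)$ be admissible. Then the field generated over $\mathbb{Q}$ by the $d^2$ numbers $e^{x_iy_j}$ has transcendence degree at least $d/2-1$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
The first statement follows from Theorem \ref{tilt}. For the second, put $d=2m+2$, and take distinct primes $\ell_1,\dots,\ell_d$ and an integer $u$ larger than all of them. Let
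$$x_i=\frac{\log\ell_i}{\log u},\qquad y_j=\log\ell_j.$$
By the lower bound for linear forms in logarithms (\cite{Ba}, Theorem 3.1), there is a constant $\gamma$, depending only on the primes, such that $|\sum h_i\log\ell_i|>T^{-\gamma}$ whenever $T\geq2$ and the $h_i$ are integers with $0<\max|h_i|\leq T$. So both tuples are admissible.

By Proposition \ref{value}, the capacity of $H(u,\ell_i,\ell_j)$ is a positive integer multiple of $e^{x_iy_j}$. By Theorem \ref{large}, these $d^2$ capacities generate a field of transcendence degree at least $m$. So some $m$ of them are algebraically independent.
\end{proof}

\section{Explicit Examples}\label{example}

The graphs of the Tilting Theorem for $\ell=2$ and $\ell=5$ are
$$H_2=G_9(6,3)\vee G_9(4,6),\qquad H_5=G_{81}(45,9)\vee G_{81}(20,36).$$
Their capacities are given by
$$\frac{\Theta(H_2)}{c_9}=3\cdot2^{\log2/\log3}=4.645\dots,\qquad\frac{\Theta(H_5)}{c_{81}}=9\cdot5^{\log2/\log3}=24.845\dots.$$
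At least one of them is transcendental, and for that graph several usual ways of determining a capacity must fail.

\begin{col}
At least one graph $G\in\{H_2,H_5\}$ has all of the following properties.
\begin{enumerate}
\item[(a)] Let $\mathcal{L}$ be a regular language over the alphabet $V(G)$ whose words of length $n$ form an independent set $\mathcal{L}_n$ of $G^n$, for every $n$. Then $\limsup|\mathcal{L}_n|^{1/n}<\Theta(G)$.
\item[(b)] For no $n\geq1$ is $\Theta(G^n)$ the optimal value of a finite semidefinite program with real algebraic coefficients.
\item[(c)] The series $\sum_n\alpha(G^n)z^n$ satisfies no nontrivial linear differential equation with polynomial coefficients.
\end{enumerate}
\end{col}

\begin{proof}
Choose $G$ with $\Theta(G)$ transcendental. The growth rate in (a) is at most $\Theta(G)$. It is the spectral radius of an integer matrix, so it is algebraic, and the inequality is strict. In (b), a finite optimal value is algebraic by the Tarski--Seidenberg Theorem, while $\Theta(G^n)=\Theta(G)^n$.

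For (c), suppose there is such an equation. Since the series has rational coefficients, linear algebra gives an equation with coefficients in $\mathbb{Q}[z]$. By Pringsheim's Theorem, the radius of convergence $1/\Theta(G)$ is a singular point of the series. So it is a root of the leading coefficient of the equation, which is impossible.
\end{proof}

For disjoint unions, (\ref{powers}) gives the independence number of every power. For example, if $G=G_3(2,1)+G_3(1,3)$, then
$$\alpha(G^n)=c_3^{\,n}\sum_{j=0}^n\binom nj\min\{2^j,3^{n-j}\}.$$
The function $2^t+3^{1-t}$ is strictly convex, and its minimal point lies in $(0,1)$, where $2^t\log2=3^{1-t}\log3$. With $p=\log3/\log6$, formula (\ref{sumformula}) becomes
$$\Theta(G)=c_3\cdot\frac{2^p}{p^p(1-p)^{1-p}}.$$
We do not know whether this particular number is transcendental.

\section{Further Questions}

1. Can one name a single graph and prove that its capacity is transcendental? For $H_2$ this amounts to the transcendence of $2^{\log2/\log3}$, which is a case of the Four Exponentials Conjecture. It would also be enough to find a graph whose capacity is a rational multiple of a number such as $2^{\sqrt2}$, $e$ or $\pi$.

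2. Our graphs are very large, and we have not tried to reduce their size. They also consist of two unequal parts, which an asymptotically optimal code uses in a definite proportion. How small can a graph with transcendental capacity be? Can it be vertex-transitive?

3. The segment in Theorem \ref{formula} has one endpoint for $\vartheta$ and one for the Haemers rank over $\mathbb{F}_2$. Is there a version of the Product Theorem with a minimum of any number of products, perhaps using ranks over fields of different characteristics? The capacity would then be a minimum over a simplex of higher dimension.

4. All capacities found here are definable in the real field with the exponential function, and they can be computed to any precision. Is either statement true for the Shannon capacity of every finite graph?

\end{document}
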